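# Sharp Kolmogorov–Barzdin estimates for retraction thickness and for complexes of unbounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 2k+1$. Gromov and Guth embedded every bounded-degree $k$-complex with $N$ simplices in an $n$-ball of radius $O(N^{1/(n-k)+\varepsilon})$, with combinatorial thickness 1 and with retraction thickness 1. For combinatorial thickness we obtain the optimal radius $C_nN^{1/(n-k)}$ with no hypothesis on the degree. For retraction thickness we improve the exponent and show that the optimal radius has order $N^{1/(n-k+1)}$. The matching lower bound comes from a new homological waist inequality.

## 1. Introduction

A *complex* is a finite simplicial complex, and its simplices are closed. We write $|X|$ for the number of simplices. The *degree* of $X$ is the largest number of simplices containing one vertex. Let $\mathcal N_T$ denote the open $T$-neighborhood. Following [GG], an embedding $\iota:X\to\mathbb R^n$ has

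- *combinatorial thickness* $T$ if disjoint simplices have images at distance at least $T$;
- *strong combinatorial thickness* $T$ if simplices $\sigma_1,\dots,\sigma_j$ have a common vertex whenever $\bigcap_i\mathcal N_T(\iota\sigma_i)\neq\emptyset$;
- *retraction thickness* $T$ if $\mathcal N_T(\iota X)$ retracts onto $\iota X$.

Let $X$ be $k$-dimensional, with $N=|X|$ and $n\ge 2k+1$. The problem is to find the smallest ball in which $X$ embeds with thickness 1.

### Previous results

**Combinatorial thickness.** Kolmogorov and Barzdin [KB] solved the problem for graphs in $\mathbb R^3$. For complexes of degree at most $L$, Gromov and Guth obtained radius $C(n,L)N^{1/(n-k)}(\log N)^{2k+2}$ [GG, Theorem 2.1]. They conjectured that the logarithm is unnecessary.

Portnoy [Po] removed the logarithm for maps of bounded overlap. A local perturbation turns such maps into thick embeddings (compare [Hu]), so I regard that conjecture as known, with a constant depending on $L$. The expanders of Evra and Kaufman [EK], inserted in [GG, Proposition 2.5], give the matching lower bound $cN^{1/(n-k)}$.

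**Retraction thickness.** For bounded degree, [GG, Theorem 3.1] gives the upper bound $O(N^{1/(n-k)+\varepsilon})$, and Portnoy's maps can be used to remove the $\varepsilon$. For $k=1$ the true order is $N^{1/n}$ [GG, §3.5].

The lower bounds in [GG] are $N^{1/n}$ for $k=2$ and $N^{1/(n-1)}$ for all $k\ge3$. The latter comes from arithmetic hyperbolic manifolds [GG, Theorem 3.2]. I know of no later improvement of these exponents. Finding the true order for $k\ge2$ is the first open problem in [GG, §3.5].

### New results

**Theorem A.** *Let $n\ge 2k+1$. Every $k$-complex with $N$ simplices, of arbitrary degree, has a PL embedding of strong combinatorial thickness 1 in an $n$-ball of radius $C_nN^{1/(n-k)}$.*

**Theorem B.** *Let $k\ge1$ and $n\ge2k+1$.*

1. *Every $k$-complex with $N$ simplices, of arbitrary degree, has a PL embedding of retraction thickness 1 in an $n$-ball of radius $C_nN^{1/(n-k+1)}$.*
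2. *There are $k$-complexes $Y$, with degree bounded in terms of $k$ and with $N=|Y|$ arbitrarily large, such that every topological embedding $\iota:Y\to\mathbb R^n$ of retraction thickness 1 satisfies*
$$\operatorname{vol}\mathcal N_1(\iota Y)\ge c_nN^{n/(n-k+1)}.$$

Thus, for retraction thickness, the worst-case radius and volume are determined up to constant factors for all $n\ge2k+1$. For every $k\ge2$, both halves of Theorem B improve the previous bounds by a power of $N$.

The lower bound follows from the next theorem, in which homology has integer coefficients.

**Theorem C.** *For each $q\ge1$ there are $c>0$ and arbitrarily large $(q+1)$-complexes $Y$ of uniformly bounded degree with the following property. For every continuous $f:Y\to\mathbb R^q$ and every $\varepsilon>0$, some open ball $B$ of radius $\varepsilon$ satisfies*
$$\operatorname{rank}\big(H_1(f^{-1}B)\to H_1(Y)\big)\ge c|Y|. \tag{1}$$
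*For each $d\ge2q+2$, the same holds for a family of closed triangulated $d$-manifolds of bounded degree.*

The dimension $q+1$ is the least possible, since a $q$-complex has a PL map to $\mathbb R^q$ with finite fibers.

**Corollary D.** *Let $d\ge4$ and $q=\lfloor d/2\rfloor-1$. There are arbitrarily large closed triangulated $d$-manifolds $M$ of bounded degree such that every embedding $\iota:M\to\mathbb R^n$ of retraction thickness 1 has $\operatorname{vol}\mathcal N_1(\iota M)\ge c_n|M|^{n/(n-q)}$.*

For $d\ge6$ this exceeds the exponent $n/(n-1)$ proved in [GG] for arithmetic hyperbolic manifolds. I do not determine the sharp exponent within the class of manifolds. For the arithmetic hyperbolic 3-manifolds in $\mathbb R^7$ discussed in [GG], Theorem B narrows the range for the radius from $[N^{1/6},N^{1/4+\varepsilon}]$ to $[N^{1/6},N^{1/5}]$.

### Sources of the methods

Routing along coordinate planes goes back to [KB] and is used in [Po] and [YB]. The new ingredient in the upper bounds is Lemma 2.1, which needs a bound only on the number of *faces* of a simplex. Local perturbation and the homotopy invariance of retraction thickness come from [GG].

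The study of the homological size of fibers goes back to Gromov [G1, G2]. Related arguments with covering spaces appear in [Al] and [AD]. The new ingredient in the lower bound is Proposition 4.2. Apart from standard topology, the proofs use two outside results: the Evra–Kaufman theorem and Falconer's slicing estimate. Both are stated below.

## 2. Contractible sets with bounded overlap

Fix integers $1\le m\le n$ and $R,D\ge1$, and write $[R]=\{1,\dots,R\}$. Let $P$ be a poset with
$$|P|\le R^m,\qquad \#\{\sigma:\sigma\le\tau\}\le D\quad\text{for every }\tau\in P.$$
There is no bound on the number of elements above a given one.

**Lemma 2.1.** *There are functions $x_1,\dots,x_n:P\to[R]$ with the following property. For all $i_1<\dots<i_m$ and $w\in[R]^m$, at most $C(n,D)$ elements of $P$ occur as the first term of a chain $\gamma_1\le\dots\le\gamma_m$ with $x_{i_l}(\gamma_l)=w_l$ for all $l$.*

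*Proof.* Let $\Gamma$ be the set of all chains $\gamma_1\le\dots\le\gamma_m$. Then $|\Gamma|\le D^{m-1}R^m$. Call a subset of $\Gamma$ *$(a,b)$-small* if there is a set of at most $a$ exceptional elements of $P$ such that at most $b$ chains in the subset have a non-exceptional first term.

For $I=\{i_1<\dots<i_j\}$ with $j\le m$, and $w\in[R]^j$, put
$$\Gamma(I,w)=\{\gamma\in\Gamma: x_{i_l}(\gamma_l)=w_l\text{ for }1\le l\le j\}.$$
We construct $x_1,x_2,\dots$ in turn, with constants $C_i=C_i(n,D)$, so that
$$\Gamma(I,w)\text{ is }(C_i,\,C_iR^{m-|I|})\text{-small whenever } I\subset\{1,\dots,i\},\ |I|\le m. \tag{2}$$
For $i=0$, take $C_0=D^{m-1}$. For $i=n$ and $|I|=m$, condition (2) proves the lemma with constant $2C_n$.

Suppose (2) holds for $i-1$, and write $C=C_{i-1}$. Consider the pairs $(I,w)$ with $I\subset\{1,\dots,i-1\}$ and $j=|I|<m$. For each pair, fix its exceptional elements and let $\Gamma^\circ(I,w)$ be the set of remaining chains. Thus $|\Gamma^\circ(I,w)|\le CR^{m-j}$.

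Call $(I,w)$ *relevant to* $\tau\in P$ if some $\gamma\in\Gamma^\circ(I,w)$ has $\gamma_{j+1}=\tau$. In that case $w$ is determined by $I$ and by $\gamma_1,\dots,\gamma_j\le\tau$. So at most $\beta=2^nD^m$ pairs are relevant to $\tau$.

Choose the values $x_i(\tau)$ one at a time. For $a\in[R]$, the *load* of the bin $(I,w,a)$ is the number of $\gamma\in\Gamma^\circ(I,w)$ for which $x_i(\gamma_{j+1})$ has already been set to $a$. Call the bin *full* if its load is at least $2\beta CR^{m-j-1}$.

Each pair $(I,w)$ has at most $R/(2\beta)$ full bins. When we come to $\tau$, at most $R/2$ values $a$ therefore give a full bin for some pair relevant to $\tau$. Let $x_i(\tau)$ be any other value.

At the end, consider a bin of positive load, and let $\tau$ be the last element that increased its load. Before that step the load was less than $2\beta CR^{m-j-1}$. The step may have added many chains, but their first terms all lie among the at most $D$ elements $\le\tau$. Declare these elements exceptional as well. This shows that $\Gamma(I\cup\{i\},(w,a))$ is $(C+D,\,2\beta CR^{m-j-1})$-small. The same is clear for a bin of load zero. Hence (2) holds with $C_i=2\beta C+D$. ∎

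Give $Q=[0,R]^n$ its unit cubical structure.

**Lemma 2.2.** *Suppose also that strictly increasing chains in $P$ have at most $n-m+1$ elements. Then there are contractible subcomplexes $S_\sigma\subset Q$, for $\sigma\in P$, such that*

- *$S_\tau\subset S_\sigma$ whenever $\sigma\le\tau$;*
- *each point of $Q$ lies in $S_\sigma$ for at most $C(n,D)$ elements $\sigma$.*

*Proof.* For a nonempty subcomplex $S\subset Q$ and $x\in[R]^n$, define the subcomplex
$$\operatorname{Cone}_x(S)=\bigcup_{j=1}^n\big\{(x_1,\dots,x_{j-1},t,a_{j+1},\dots,a_n): t\in[0,R],\ a\in S\big\}.$$
The piece $j=1$ contains $S$. To contract $\operatorname{Cone}_x(S)$, move the first coordinate linearly to $x_1$, then the second to $x_2$, and so on. A point of the $j$-th piece is fixed before stage $j$. During stage $l\ge j$ it lies in the $l$-th piece. So $\operatorname{Cone}_x(S)$ is contractible.

Let $x(\sigma)=(x_1(\sigma),\dots,x_n(\sigma))$ be given by Lemma 2.1. For maximal $\sigma$, put $S_\sigma=\{x(\sigma)\}$. Otherwise, put
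$$S_\sigma=\operatorname{Cone}_{x(\sigma)}\Big(\bigcup_{\tau>\sigma}S_\tau\Big).$$
These sets are contractible and nested as required.

Let $h(\sigma)\le n-m$ be the largest number of steps in a strictly increasing chain starting at $\sigma$. We claim that for each $z\in S_\sigma$ there are a set $I$ of at least $n-h(\sigma)$ indices and elements $\tau_i\ge\sigma$, weakly increasing in $i\in I$, such that
$$z_i=x_i(\tau_i)\quad\text{for all }i\in I.$$

This is clear for maximal $\sigma$. Otherwise
$$z=(x_1(\sigma),\dots,x_{j-1}(\sigma),t,a_{j+1},\dots,a_n)$$
for some $a\in S_\tau$ with $\tau>\sigma$. Take the data for $a$ given by induction. Delete $j$ from $I$, and replace $\tau_i$ by $\sigma$ for $i<j$. Since $h(\sigma)\ge h(\tau)+1$, the claim follows.

Now fix $z\in Q$. In the claim we may shrink $I$ to size $m$. There are $\binom nm$ choices of $I$. For each choice, Lemma 2.1 bounds the number of possible first terms $\tau_{\min I}$. For each first term there are at most $D$ possibilities for $\sigma$. ∎

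## 3. The upper bounds

The following lemma is a version of the perturbation argument in [GG, §3.4].

**Lemma 3.1.** *Let $n\ge2k+1$, and let $W$ be a complex. Let $Z$ be a subcomplex of the product cell complex $Q\times W$. Suppose that $\dim Z\le k$ and that $Z\cap(\{z\}\times W)$ has at most $\nu$ cells for each lattice point $z$.*

*Then the barycentric subdivision of $Z$ embeds linearly in $[0,R+1]^n$ with strong combinatorial thickness $\rho=\rho(n,\nu)\in(0,1]$. Moreover, there is a map $r:\mathcal N_\rho(Z)\to Z$ with $r|_Z\simeq\mathrm{id}$.*

*Proof.* A vertex $v$ of the subdivision corresponds to a cell $e\times s$. Let $u(v)\in\mathbb Z^n$ be the least corner of the cube $e$. The map $u$ is at most $2^n\nu$-to-one, and adjacent vertices satisfy $\|u(v)-u(v')\|_\infty\le1$.

Greedily color the vertices with $13^n2^n\nu$ colors so that distinct vertices with $\|u(v)-u(v')\|_\infty\le6$ have different colors. For each color $i$, fix a point $a_i\in(0,1)^n$, such that all coordinates of all these points are algebraically independent over $\mathbb Q$. This choice depends only on $n$ and $\nu$. Place $v$ at $u(v)+a_{\operatorname{color}(v)}$ and extend linearly. Any $n+1$ or fewer vertices of distinct colors are then affinely independent.

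For $y\in\mathbb R^n$, let $Z_y$ consist of the simplices whose images meet the open unit ball about $y$, together with their faces. All its vertices lie at $\ell^\infty$-distance less than 3 from $y$, so they have distinct colors. Two simplices have at most $2k+2\le n+1$ vertices in total. Hence the map is injective on each $Z_y$, and therefore on $Z$.

Up to integer translation, the geometric complexes $Z_y$ belong to a finite list depending only on $n$ and $\nu$. If finitely many compact sets have empty intersection, so do their sufficiently small neighborhoods. Choose $\rho\le1$ that works for every family of simplices with empty intersection in every complex on the list. This gives strong combinatorial thickness $\rho$.

For $y\in\mathcal N_\rho(Z)$ and a vertex $v$ with open star $\operatorname{st}v$, put
$$\lambda_v(y)=\min\{1,\operatorname{dist}(y,Z\setminus\operatorname{st}v)\}-\operatorname{dist}(y,Z)\ge0.$$
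This is positive exactly when all the nearest points of $Z$ to $y$ lie in $\operatorname{st}v$. The carriers of these nearest points have a common vertex, so some $\lambda_v(y)$ is positive. Define
$$r(y)=\frac{\sum_v\lambda_v(y)\,v}{\sum_v\lambda_v(y)}.$$
Then $r(y)$ lies in the carrier of any nearest point. In particular, $r$ maps into $Z$, and $r|_Z$ is linearly homotopic to the identity. ∎

We also use general position: for $n\ge2k+1$, every map from a $k$-complex to $\mathbb R^n$ can be uniformly approximated by PL embeddings [RS, Chapter 5].

### Proof of Theorem A

Apply Lemma 2.2 to the poset of simplices of $X$, with
$$D=2^{k+1},\qquad m=n-k,\qquad R=\lceil N^{1/m}\rceil.$$
For a subcomplex $X'\subset X$, put
$$Z(X')=\bigcup_{\sigma\subset X'}S_\sigma\times\sigma\subset Q\times X.$$
Adding a simplex $\sigma$ to $X'$ along its boundary attaches $S_\sigma\times\sigma$ to $Z(X')$ along $S_\sigma\times\partial\sigma$. Since $S_\sigma$ is contractible, induction and the gluing lemma for homotopy equivalences show that $Z(X')\to X'$ is a homotopy equivalence.

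In particular, each $Z(\sigma)$ is contractible, so its $k$-skeleton is $(k-1)$-connected. By induction over skeleta, we obtain a map
$$g:X\to Z(X)^{(k)}\quad\text{with}\quad g(\sigma)\subset Z(\sigma)^{(k)}\text{ for every }\sigma.$$

By Lemma 2.2, the number of cells of $Z(X)$ over a lattice point is bounded in terms of $n$. Embed $Z(X)^{(k)}$ by Lemma 3.1, with $\rho=\rho(n)$. Let $\iota:X\to\mathbb R^n$ be a PL embedding within $\rho/2$ of $g$.

Suppose $y\in\bigcap_i\mathcal N_{\rho/2}(\iota\sigma_i)$. For each $i$, the point $y$ is at distance less than $\rho$ from some simplex of the subdivided $Z(\sigma_i)^{(k)}$. These simplices have a common vertex, and its projection to $X$ lies in every $\sigma_i$. So the $\sigma_i$ have a common vertex.

Thus $\iota$ has strong combinatorial thickness $\rho/2$. Rescaling by $2/\rho$ finishes the proof. ∎

### Proof of Theorem B(1)

Up to homotopy we may merge all the vertices of $X$, and this shortens the chains in the poset by one.

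First assume that $X$ is connected. Let $W=X/X^{(0)}$, with base point $*$, and let $\bar\sigma\subset W$ be the image of $\sigma$. The original vertices have disjoint closed stars in the second barycentric subdivision of $X$. That subdivision therefore descends to a triangulation of $W$, in which each $\bar\sigma$ has at most $C(k)$ simplices.

The inclusion $X^{(0)}\subset X$ is null-homotopic. By homotopy extension, $\mathrm{id}_X$ is homotopic to a map that is constant on $X^{(0)}$. So the quotient map $X\to W$ has a left homotopy inverse.

Apply Lemma 2.2 to the poset of simplices *of positive dimension*. Its strictly increasing chains have at most $k$ elements, so we may take
$$m=n-k+1,\qquad R=\lceil N^{1/m}\rceil.$$
Put
$$Z=(Q\times\{*\})\ \cup\bigcup_{\dim\sigma\ge1}S_\sigma\times\bar\sigma\ \subset\ Q\times W.$$
This space is built from the contractible space $Q$ by attaching the sets $S_\sigma\times\sigma$ along $S_\sigma\times\partial\sigma$, in order of increasing dimension. The space $W$ is built from $*$ by attaching the cells $\sigma$ in the same order. By the gluing lemma, $Z\to W$ is a homotopy equivalence. Using cellular approximation, we obtain maps
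$$g:X\to Z^{(k)},\qquad p:Z^{(k)}\to X,\qquad pg\simeq\mathrm{id}_X.$$

Again the number of cells of $Z$ over a lattice point is bounded in terms of $n$. Embed $Z^{(k)}$ by Lemma 3.1, obtaining $\rho=\rho(n)$ and $r$. Let $\iota$ be a PL embedding within $\rho/2$ of $g$.

The set $U=\mathcal N_{\rho/2}(\iota X)$ lies in $\mathcal N_\rho(Z^{(k)})$. So does the linear homotopy from $\iota$ to $g$. Hence
$$pr\iota\simeq prg\simeq pg\simeq\mathrm{id}_X.$$
Thus the restriction of $\iota pr:U\to\iota X$ to $\iota X$ is homotopic to the identity. The polyhedral pair $(U,\iota X)$ has the homotopy extension property, so $\iota pr$ is homotopic to a retraction. Rescaling by $2/\rho$ settles the connected case.

In general, let the components of $X$ have $N_i$ simplices. Embed each component so that its unit neighborhood lies in the interior of a cube whose side $s_i\le C_nN_i^{1/m}$ is a power of 2. Since $m\le n$,
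$$\sum_i s_i^n\le (C_nN^{1/m})^n.$$
Let $s$ be the least power of 2 with $s\ge C_nN^{1/m}$. Placing the cubes in dyadic positions, largest first, packs them in a cube of side $s$. The unit neighborhoods are disjoint, so the retractions combine. ∎

## 4. The homological waist inequality

All chain and cochain complexes in this section have coefficients in $\mathbb F_2$. The group $H_1$ still has integer coefficients. For a cochain $z$, let $|z|$ be the size of its support.

### 4.1. Expanders and chain maps

**Theorem (Evra–Kaufman [EK, Corollary 1.12]).** *For each $q\ge1$ there are $L,\lambda\ge1$ and $\mu>0$, and arbitrarily large pure $q$-complexes $X$ of degree at most $L$, such that:*

- **(E1)** *Every coboundary $z$ of degree $1\le j\le q$ equals $\delta a$ for some $a$ with $|a|\le\lambda|z|$.*
- **(E2)** *Every cocycle $z$ of degree $j\le q-1$ with $|z|<\mu|X|$ is a coboundary if $j\ge1$, and is zero if $j=0$.*

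The theorem is stated in [EK] for a weighted norm. For pure complexes of bounded degree, that norm is comparable to $|z|/|X|$.

Fix such an $X$. The next lemma is the proof of the overlap theorem of Gromov [G2] and Dotterrer–Kaufman–Wagner [DKW], carried out for chain maps.

**Lemma 4.1.** *Let $K$ be a triangulated $q$-cube of degree at most $b$. Let $\kappa:C_*(X)\to C_*(K)$ be a chain map that sends each vertex to a sum of an odd number of vertices. Then some simplex of $K$ occurs in $\kappa(\sigma)$ for at least $c|X|$ simplices $\sigma$, where $c=c(q,b,\lambda,\mu)>0$.*

*Proof.* Identify each simplex $t$ of $K$ with its indicator cochain. We must bound $w=\max_t|\kappa^*t|$ from below. Put $a_q=1$ and $a_j=1+b\lambda a_{j+1}$ for $j<q$. Suppose that $a_0w<\mu|X|$.

For $j=q,\dots,1$, we construct linear maps $F:C^j(K)\to C^{j-1}(X)$ such that every $j$-simplex $t$ satisfies
$$\delta Ft=z_t:=\kappa^*t+F\delta t,\qquad |Ft|\le\lambda a_jw.$$
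For $j=q$ we have $\delta t=0$. Since $H^q(K)=0$, the cochain $z_t=\kappa^*t$ is a coboundary, and (E1) supplies $Ft$.

For $0\le j<q$, the identity in degree $j+1$ gives $\delta z_t=0$. Also,
$$|z_t|\le w+b\lambda a_{j+1}w=a_jw<\mu|X|.$$
If $j\ge1$, then (E2) and (E1) supply $Ft$. If $j=0$, then (E2) gives $z_t=0$. Summing over the vertices of $K$ yields
$$0=\kappa^*\mathbf 1+F\delta\mathbf 1=\mathbf 1,$$
a contradiction. ∎

### 4.2. The complex $Y$

Let $A$ be the set of simplices of $X$. For $\sigma\in A$, put $A_\sigma=\{\tau\in A:\tau\supseteq\sigma\}$. By purity and the degree bound,
$$q+1-\dim\sigma\le|A_\sigma|\le L. \tag{3}$$

Give $\mathbb T=\mathbb R/\mathbb Z$ one vertex and one edge. Regard $\mathbb T^{A_\sigma}$ as a coordinate subtorus of $\mathbb T^A$. Define
$$Y=\text{the }(q+1)\text{-skeleton of }\ \bigcup_{\sigma\in A}\sigma\times\mathbb T^{A_\sigma}\ \subset\ X\times\mathbb T^A.$$
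The cells of $Y$ over the interior of $\sigma$ are the products of $\sigma$ with the cells of $\mathbb T^{A_\sigma}$ of dimension at most $q+1-\dim\sigma$. The space $Y$ has dimension $q+1$ and contains $X=X\times\{0\}$.

To triangulate $Y$, cut each circle into three edges and subdivide the resulting product cells barycentrically. By (3), each piece $Y\cap(\sigma\times\mathbb T^{A_\sigma})$ has boundedly many simplices. Each point lies in at most $L$ pieces. So $Y$ has bounded degree, and
$$|X|\le|Y|\le C(q,L)|X|.$$

Let $Y_\sigma$ be the part of $Y$ over the closed simplex $\sigma$. Projection to the torus gives a homomorphism
$$\theta:H_1(Y)\to H_1(\mathbb T^A)=\mathbb Z^A.$$

Now let $K$ be a $q$-complex, and let $f:Y\to K$ be simplicial on some subdivision of $Y$. For a simplex $t$ of $K$, let $\operatorname{st}t$ be its open star, the union of the interiors of the simplices containing $t$. Put
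$$U_{\sigma,t}=Y_\sigma\cap f^{-1}(\operatorname{st}t),\qquad E_\sigma=\{t:\ \theta\text{ is nonzero on some loop in }U_{\sigma,t}\}.$$
The set $U_{\sigma,t}$ grows when $t$ is replaced by a face, so $E_\sigma$ is a subcomplex of $K$. Also, $E_\tau\subset E_\sigma$ whenever $\tau\subset\sigma$.

**Proposition 4.2.** *There is a chain map $\kappa:C_*(X)\to C_*(K)$ that sends each vertex to a sum of an odd number of vertices and satisfies $\kappa(\sigma)\in C_*(E_\sigma)$ for every $\sigma$.*

*Proof.* Let $G=\mathbb Z^A$ and $\Lambda=\mathbb F_2[G]$. A tilde denotes the full preimage in $X\times\mathbb R^A$, on which $G$ acts by translations. We write $f$ also for the composition $\widetilde Y\to Y\to K$.

**Step 1: complexes of free modules in degrees at most $q$.** Fix $\sigma$. Consider the pairs $(t,\Omega)$, where $t$ is a simplex of $K$ and $\Omega$ is a component of $\widetilde U_{\sigma,t}$. Give such a pair degree $\dim t$, and set
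$$\partial(t,\Omega)=\sum_{t'\text{ a facet of }t}(t',\Omega'),$$
where $\Omega'$ is the component of $\widetilde U_{\sigma,t'}$ containing $\Omega$. Each term of $\partial^2(t,\Omega)$ occurs twice, so the pairs form the basis of a chain complex. Let $\mathcal M_\sigma$ be its quotient by the span of the pairs with $t\in E_\sigma$.

If $g\in G$ preserves $\Omega$, then a path in $\Omega$ from a point to its $g$-translate projects to a loop in $U_{\sigma,t}$ with $\theta$-value $g$. For $t\notin E_\sigma$ this forces $g=0$. Therefore **$\mathcal M_\sigma$ is a complex of free $\Lambda$-modules, concentrated in degrees $0,\dots,q$.** These modules are finitely generated, because each $U_{\sigma,t}$ is a finite union of open simplices.

For $\tau\subset\sigma$, inclusion of components gives a chain map $\mathcal M_\tau\to\mathcal M_\sigma$. These maps respect composition. Call a family of maps indexed by $\sigma$ *natural* if it commutes with the maps induced by all inclusions $\tau\subset\sigma$.

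**Step 2: a natural chain map.** For a simplex $s$ of the subdivided $\widetilde Y_\sigma$, let $\Omega(s)$ be the component of $\widetilde U_{\sigma,f(s)}$ containing the interior of $s$. Send $s$ to $(f(s),\Omega(s))$ if $f$ is injective on $s$, and to zero otherwise.

If $s'$ is a face of $s$, then $\operatorname{int}s\cup\operatorname{int}s'$ is connected and lies over $\operatorname{st}f(s')$. Hence $\Omega(s)\subset\Omega(s')$. It follows that our assignment commutes with $\partial$. In particular, when $\dim f(s)=\dim s-1$, the two nondegenerate facets give the same pair and cancel.

Composing with the subdivision map gives a natural family of $\Lambda$-linear chain maps
$$\varphi_\sigma:C_*(\widetilde Y_\sigma)\to\mathcal M_\sigma.$$
Here and below, $C_*(\widetilde Y_\sigma)$ is the cellular complex of the unsubdivided product cells.

**Step 3: local vanishing.** Let $C_*^\sigma$ be the span of the cells of $\widetilde Y$ over the interior of $\sigma$. Let $\partial^\circ$ be the part of the boundary operator that stays over the interior of $\sigma$. We claim:

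$(*)$ *If $i\le q$, and $\psi$ is a $\Lambda$-linear map from $C_i^\sigma$ to a finitely generated free $\Lambda$-module with $\psi\partial^\circ=0$, then $\psi=\eta\partial^\circ$ for some $\Lambda$-linear $\eta$.*

It suffices to treat the target $\Lambda$. In degrees at most $q+1$, the complex $(C_*^\sigma,\partial^\circ)$ is the cubical chain complex of
$$\mathbb R^{A_\sigma}\times\mathbb Z^{A\setminus A_\sigma},$$
shifted up by $\dim\sigma$. Taking the coefficient of the identity of $G$ identifies $\Lambda$-linear maps to $\Lambda$ with finitely supported $\mathbb F_2$-cochains.

So $(*)$ asserts that the compactly supported cohomology of a disjoint union of copies of $\mathbb R^{A_\sigma}$ vanishes in degree $i-\dim\sigma$. This holds because $i-\dim\sigma<|A_\sigma|$, by (3).

**Step 4: $\varphi$ is naturally null-homotopic.** Let $\mathcal H^a$ be the space of natural families of $\Lambda$-linear maps $C_*(\widetilde Y_\sigma)\to\mathcal M_\sigma$ that lower degree by $a$. Define
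$$\mathcal D:\mathcal H^a\to\mathcal H^{a+1},\qquad \mathcal D\psi=\partial\psi+\psi\partial.$$
Then $\mathcal D^2=0$ and $\mathcal D\varphi=0$.

As a graded module, $C_*(\widetilde Y_\sigma)=\bigoplus_{\tau\subseteq\sigma}C^\tau_*$. So an element $\psi\in\mathcal H^a$ is the same as an arbitrary collection of $\Lambda$-linear maps
$$\psi_{\sigma,i}:C^\sigma_{i+a}\to(\mathcal M_\sigma)_i,\qquad \sigma\in A,\quad 0\le i\le q.$$
Assign to the component $\psi_{\sigma,i}$ the *weight* $\dim\sigma-i$. We have
$$(\mathcal D\psi)_{\sigma,i}=\psi_{\sigma,i}\,\partial^\circ+\big(\text{terms linear in }\psi_{\sigma,i+1}\text{ and in }\psi_{\tau,i}\text{ for facets }\tau\subset\sigma\big).$$
All the components in parentheses have weight one less than $\psi_{\sigma,i}$.

Suppose that $\psi\in\mathcal H^0$ satisfies $\mathcal D\psi=0$ and vanishes in weights less than $\ell$. Its components of weight $\ell$ then satisfy $\psi_{\sigma,i}\partial^\circ=0$. By Step 1 and $(*)$, they have the form $\eta_{\sigma,i}\partial^\circ$. Let $\eta\in\mathcal H^{-1}$ have these components in weight $\ell$ and vanish in all other weights. Then $\psi+\mathcal D\eta$ is $\mathcal D$-closed and vanishes in weights at most $\ell$.

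There are only finitely many weights. Repeating this step gives a natural family $H\in\mathcal H^{-1}$ with
$$\varphi_\sigma=\partial H_\sigma+H_\sigma\partial. \tag{4}$$

**Step 5: the chain map $\kappa$.** Forgetting $\Omega$ gives natural chain maps $p_\sigma:\mathcal M_\sigma\to C_*(K,E_\sigma)$. Let $f_\#:C_*(X)\to C_*(K)$ be induced by subdivision followed by $f|_{X\times\{0\}}$.

For each $\sigma$, regard $\sigma\times\{0\}$ as a cell of $\widetilde Y_\sigma$. Choose a chain $h(\sigma)\in C_{\dim\sigma+1}(K)$ representing $p_\sigma H_\sigma(\sigma\times\{0\})$. Evaluate (4) on $\sigma\times\{0\}$ and apply $p_\sigma$. By naturality,
$$f_\#(\sigma)\equiv\partial h(\sigma)+h(\partial\sigma)\pmod{C_*(E_\sigma)}.$$
Thus $\kappa=f_\#+\partial h+h\partial$ is a chain map with $\kappa(\sigma)\in C_*(E_\sigma)$. For a vertex $v$, the chain $\kappa(v)=f(v)+\partial h(v)$ has an odd number of terms. ∎

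### 4.3. Proof of Theorem C for complexes

Let $f_0:Y\to\mathbb R^q$ be continuous. Choose a cube containing its image. Give the cube a standard grid triangulation $K$ with simplices of diameter less than $\varepsilon/3$. The degree of $K$ is bounded in terms of $q$ alone. Let $f:Y\to K$ be a simplicial approximation to $f_0$ on a subdivision of $Y$.

By Proposition 4.2 and Lemma 4.1, there is a simplex $t$ of $K$ for which the set
$$\Sigma=\{\sigma\in A:t\in E_\sigma\}$$
has at least $c|X|$ elements. The set $f^{-1}(\operatorname{st}t)$ lies in $f_0^{-1}(B)$, where $B$ is the $\varepsilon$-ball about a vertex of $t$.

For each $\sigma\in\Sigma$, choose a loop in $U_{\sigma,t}$ with nonzero $\theta$-value $g_\sigma\in\mathbb Z^A$. The loop lies in $Y_\sigma$, so $g_\sigma$ is supported on the coordinates $\tau$ with $\tau\cap\sigma\ne\emptyset$. Put $L'=(q+1)L$. Each $g_\sigma$ has at most $L'$ nonzero coordinates. Each coordinate is nonzero in $g_\sigma$ for at most $L'$ simplices $\sigma$.

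Suppose the vectors $g_\sigma$ span a rational vector space of dimension $r$, and choose a basis among them. The union of the supports of the basis vectors has at most $rL'$ elements. It contains the support of every $g_\sigma$. Hence $|\Sigma|\le rL'^2$, and so
$$\operatorname{rank}\big(H_1(f_0^{-1}B)\to H_1(Y)\big)\ge r\ge \frac{c|X|}{L'^2}\ge c'|Y|.$$
All constants depend only on $q$. ∎

### 4.4. Proof of Theorem C for manifolds

We use a standard thickening construction; compare [GG, §2.3, Example 2].

**Lemma 4.3.** *Let $Y$ be a $k$-complex of degree at most $L$, with $k\ge1$, and let $d\ge2k$. There is a closed triangulated $d$-manifold $M$ of degree at most $C(d,L)$, with $|M|\le C(d,L)|Y|$, and there are maps $g:Y\to M$ and $p:M\to Y$ with $pg\simeq\mathrm{id}_Y$.*

*Proof.* Color the vertices of $Y$ with $L^2+1$ colors so that distinct vertices at edge distance at most 2 have different colors. This defines a simplicial map $\chi$ from $Y$ to the $k$-skeleton of a fixed simplex. The map is injective on each closed vertex star.

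Fix a PL embedding of that skeleton in $S^{d+1}$. Fix also a triangulation $T$ of $S^{d+1}$ containing a subdivision of the skeleton, and pull the subdivision back to $Y$. Now $\chi:Y\to T$ is simplicial and injective on closed vertex stars. The size and degree of $Y$ have changed by bounded factors.

For a simplex $t$ of $T$, let $D_t$ be the closed star of its barycenter in the second barycentric subdivision. These sets are the handles of the standard handle decomposition associated with $T$ [RS, Chapter 6]. The handle $D_t$ has index $\dim t$. Two handles meet only when one of their simplices is a face of the other. The handles belonging to a subcomplex form a regular neighborhood of it.

Take a copy of $D_{\chi(y)}$ for each simplex $y$ of $Y$. Whenever $y'\subset y$, glue the two copies along $D_{\chi(y')}\cap D_{\chi(y)}$. Call the result $W$.

All faces and cofaces of $y$ lie in one closed vertex star, on which $\chi$ is injective. Near the handle of $y$, the space $W$ therefore agrees with the regular neighborhood of that embedded star. So $W$ is a compact PL $(d+1)$-manifold and a regular neighborhood of $Y$, with handles of index at most $k$. Each handle has bounded size and meets boundedly many others. Thus $M=\partial W$ satisfies the size and degree bounds.

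Dually, $W$ is obtained from a collar of $M$ by attaching handles of index at least $d+1-k\ge k+1$. So the inclusion $Y\subset W$ is homotopic to a map $g$ into $M$. Let $p$ be the restriction to $M$ of a retraction $W\to Y$. ∎

Apply the lemma to the complexes $Y$ of §4.2, with $k=q+1$. Given $f:M\to\mathbb R^q$, apply (1) to $fg$. The map $H_1((fg)^{-1}B)\to H_1(Y)$ factors as
$$H_1((fg)^{-1}B)\xrightarrow{\,g_*\,}H_1(f^{-1}B)\longrightarrow H_1(M)\xrightarrow{\,p_*\,}H_1(Y).$$
The middle map therefore has rank at least $c|Y|\ge c'|M|$. In particular, $|M|\to\infty$ as $|Y|\to\infty$. This completes the proof of Theorem C. ∎

## 5. The lower bounds

We use Falconer's slicing estimate [Fa], in the integrated form of the statement in [GG, §1.1].

**Slicing estimate.** *Let $1\le q<n/2$, and let $U\subset\mathbb R^n$ be a bounded open set of volume $V$. There is an orthogonal projection $\pi$ onto a $q$-plane such that every ball $B$ in that plane satisfies*
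$$\operatorname{vol}_n(U\cap\pi^{-1}B)\le C_nV^{1-q/n}\operatorname{vol}_q(B).$$

**Proposition 5.1.** *Suppose $Y$ has property (1) for maps to $\mathbb R^q$, where $1\le q<n/2$. Then every embedding $Y\subset\mathbb R^n$ of retraction thickness 1 satisfies*
$$\operatorname{vol}\mathcal N_1(Y)\ge c'|Y|^{n/(n-q)},\qquad c'=c'(c,n)>0.$$

*Proof.* Let $U=\mathcal N_1(Y)$ have volume $V$, and choose $\pi$ by the slicing estimate. By (1), there is a unit ball $B$ such that, for $F=Y\cap\pi^{-1}B$, the map $H_1(F)\to H_1(Y)$ has rank at least $c|Y|$.

Choose a maximal set of points $y_1,\dots,y_s\in F$ at pairwise distances at least 1. Let $O$ be the union of the open unit balls about these points. Then
$$F\subset O\subset U\cap\pi^{-1}(2B),$$
where $2B$ is the concentric ball of radius 2. The balls of radius $1/2$ about the $y_i$ are disjoint, so $s\le C_nV^{1-q/n}$.

The set $O$ is homotopy equivalent to the nerve of its covering by the unit balls. Each ball meets at most $5^n$ others, so $\operatorname{rank}H_1(O)\le5^ns$.

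Using the retraction, the inclusion $F\subset Y$ factors as $F\subset O\subset U\to Y$. Therefore
$$c|Y|\le\operatorname{rank}H_1(O)\le C_n'V^{1-q/n},$$
which proves the proposition. ∎

**Proof of Theorem B(2).** For $k\ge2$, apply Proposition 5.1 to the complexes of Theorem C with $q=k-1$.

The case $k=1$ is due to Gromov and Guth. Take connected trivalent graphs, whose first Betti number is at least $c|Y|$. The covering argument above, with $F=Y$, gives $V\ge c_n|Y|$. ∎

**Proof of Corollary D.** An embedding of a closed $d$-manifold in $\mathbb R^n$ requires $n>d\ge2q+2$. So Proposition 5.1 applies to the manifolds of Theorem C. ∎
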